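# Counting reflections: Remling's theorem with optimal bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Remling proved that the right limits of a Jacobi matrix are reflectionless on its absolutely continuous spectrum, and that its coefficients can therefore be predicted from finitely many earlier ones. I derive the first statement from a sharp inequality for arbitrary bounded Jacobi matrices: well separated reflections add up. In particular, if the spectral density is at least $\delta$ on a Borel set, then the coefficients are far from reflectionless on that set at only $O(\log 1/\delta)$ sites. I also find the best possible prediction error, up to constant factors, for every Borel set. Its exponential rate is a logarithmic capacity.

## 1. Introduction and statement of main results

### 1.1. Introduction

Let $J$ be a bounded Jacobi matrix,
$$(Ju)(n)=a(n)u(n+1)+a(n-1)u(n-1)+b(n)u(n).$$
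Discrete Schrödinger operators are the case $a=1$, $b=V$. Building on work of Breimesser and Pearson [BP], Remling [R1, Theorem 1.4] proved that all right limits of a half line matrix $J$ are reflectionless on $\Sigma_{ac}$, the essential support of the absolutely continuous spectrum. He deduced the Oracle Theorem [R1, Theorem 1.2]: far enough out, each coefficient is nearly a fixed function of finitely many preceding ones.

This leaves two questions. At how many sites can the coefficients be far from reflectionless? And how many past values does the oracle need?

The later versions for CMV matrices [BRZ], canonical systems [BLY] and matrix coefficients [A, CF] are again limit statements. Sum rules such as those of [KS] do count exceptional sites, but they use the whole of a special essential spectrum. When only a Lyapunov exponent is known to vanish, Kotani [Ko] and Krüger [Kr] obtain almost sure or averaged conclusions. I know of no earlier estimate for the memory of the oracle.

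Here both questions are answered, up to constant factors, for an arbitrary Borel set of energies. The proofs use neither Remling's theorem nor that of Breimesser and Pearson.

### 1.2. Notation

Let $\mathcal J^C$ be the set of whole line Jacobi matrices $W$ with $a(n)\ge0$ and $\|W\|\le C$. It is compact and metrizable in the product topology, and $S$ denotes the shift. Half line matrices live on $n\ge1$ and have $a(n)>0$; we embed them in $\mathcal J^C$ by extending the coefficients by zero. We write $w$ for the density of the absolutely continuous part of the spectral measure of $\delta_1$, so $\Sigma_{ac}=\{w>0\}$. Throughout, $A\subset\mathbb R$ is a bounded Borel set with $|A|>0$.

For $z\in\mathbb C^+$, put
$$
\begin{aligned}
m_+(n,z)&=a(n)^2\langle\delta_{n+1},(W_{>n}-z)^{-1}\delta_{n+1}\rangle,\\
m_-(n,z)&=z-b(n)+a(n-1)^2\langle\delta_{n-1},(W_{<n}-z)^{-1}\delta_{n-1}\rangle,
\end{aligned}
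$$
where subscripts denote restrictions. These are the $m$ functions of [R1] multiplied by $a(n)^2$, and they depend continuously on $W$. We omit $n$ if $n=0$. The class $\mathcal R(A)$ of matrices *reflectionless* on $A$ is defined by $m_+(t)=-\overline{m_-(t)}$ for almost every $t\in A$. When the $a(n)$ are positive, the transfer matrix is
$$T_N(t)=\prod_{n=N}^{1}\frac1{a(n-1)}\begin{pmatrix}t-b(n)&-a(n-1)^2\\1&0\end{pmatrix}.$$

### 1.3. The optimal oracle

The simplest consequence of our results concerns potentials with finitely many values.

**Theorem 1.1.** *Given $A$ and a finite set $\mathcal V\subset\mathbb R$, there are $p\in\mathbb N$ and $M$ such that, for all $V:\mathbb Z\to\mathcal V$ and all $N$,*
$$\#\{1\le n\le N:V(n+p)\ne V(n)\}\le M\Big(1+\int_A\log\|T_N(t)\|\,dt\Big).$$

If the right half line has absolutely continuous spectrum, the right side is bounded for a suitable $A$ [LS1]. This gives back the eventual periodicity of [R1, Theorem 1.1].

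To discuss prediction in general, list the coefficients as a single sequence
$$b(1),\ a(1)^2,\ b(2),\ a(2)^2,\ \ldots\tag{1.1}$$
An *oracle with memory $L$* is any function that receives $2L$ consecutive terms and the parity of their position, and guesses the next term. Its *error* on $J$ is the $\limsup$ of the distance between guess and truth.

For $A\subset[-2,2]$, let $e_L(A)$ be the infimum, over all such oracles, of the worst error on bounded half line matrices with
$$\sigma_{ess}\subset[-2,2],\qquad\Sigma_{ac}\supset A.$$
The first condition is a normalization: any uniformly bounded family satisfies it after rescaling. Put $B=[-2,2]\setminus A$ and
$$E_n=\min_{P=t^n+\cdots}\int_B|P(t)|\,dt,\qquad
\kappa=\inf\{\operatorname{cap}B':B'\subset B\text{ Borel},\ |B\setminus B'|=0\},$$
where cap is logarithmic capacity.

**Theorem 1.2 (The optimal oracle).** *Let $A\subset[-2,2]$ and $L\ge1$.*

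*(a) We have*
$$\frac1{4\pi}E_{L+2}\le e_L(A)\le\frac8\pi E_{L-1}.$$
*The upper bound holds for an explicit oracle that is rational in the $a(n)$, $b(n)$.*

*(b) $E_n\to0$, and $\frac14|B|E_n\le E_{n+1}\le2E_n$. Thus $e_L(A)$ is comparable to $E_L$, with constants depending only on $|B|$.*

*(c) $e_L(A)\le\frac{32}\pi\kappa^L$, and $\lim_{L\to\infty}e_L(A)^{1/L}=\kappa$.*

*(d) For every $\epsilon>0$ there are $M,\eta>0$, depending on $A,L,\epsilon$, with the following property. If $\|J\|\le2$, $0<\delta\le1$ and $|\{t\in A:w(t)<\delta\}|\le\eta$, then at most $M\log(2/\delta)$ guesses of the explicit oracle are off by more than $\frac8\pi E_{L-1}+\epsilon$.*

So if $0<\kappa<1$, the least memory that gives accuracy $\epsilon$ is asymptotic to $\log\epsilon/\log\kappa$. We have $\kappa<1$ whenever $A$ contains an interval; for instance, $\kappa=\frac12\sqrt{4-\alpha^2}$ for $A=[-\alpha,\alpha]$. For general compact $A$, the error can tend to zero arbitrarily slowly (Sect. 7).

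The upper bound applies to Schrödinger operators, but the lower bound uses variable $a(n)$. I have not determined the exact rate in the Schrödinger class. The next result shows that logarithmic memory can be necessary there too.

**Theorem 1.3.** *Let $C>0$ and let $A\subset(0,2)$ be a compact interval. For potentials with $\|V\|_\infty\le C$ and $\Sigma_{ac}\supset A$, the best error in predicting $V(n)$ from the previous $L\ge1$ values lies between $e^{-c_1L}$ and $c_2e^{-c_3L}$, where the $c_j>0$ depend only on $A,C$.*

### 1.4. The basic result

For $x,y\in\mathbb C^+$, let
$$\lambda(x,y)=\log\frac{|x+y|^2}{4\operatorname{Im}x\operatorname{Im}y}\ge0,$$
and let $\lambda(x,y)=\infty$ if $x$ or $y$ is real. Define
$$\lambda_W(t)=\lambda(m_-(t),m_+(t)),\qquad\mathcal L_A(W)=\int_A\lambda_W(t)\,dt.$$
In scattering terms, $e^{-\lambda_W}$ is the transmission probability. Since $m_++m_-$ cannot vanish on a set of positive measure, $\mathcal L_A(W)=0$ if and only if $W\in\mathcal R(A)$.

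A continuous function on $\mathcal J^C$ essentially sees only a finite window of coefficients. Our basic result says that lower bounds for $\mathcal L_A$ obtained from distant windows may be added, whatever lies between the windows.

**Theorem 1.4.** *Let $f:\mathcal J^C\to\mathbb R$ be continuous, with $f<\mathcal L_A$ everywhere. Then there are $\ell\in\mathbb N$ and $\eta>0$ such that*
$$\sum_{j=1}^kf(S^{n_j}W)\le\mathcal L_{A'}(W)\tag{1.2}$$
*for all $W\in\mathcal J^C$, all $k\ge1$, all integers $n_j$ with $n_{j+1}-n_j\ge\ell$, and all Borel sets $A'\subset A$ with $|A\setminus A'|\le\eta$.*

The case $k=1$ shows that $f\le\mathcal L_A$ is necessary. There are many admissible $f$: their supremum is $\mathcal L_A$ (Lemma 2.3).

That logarithms of transmission probabilities add after averaging over a random phase is an observation of Anderson, Thouless, Abrahams and Fisher [ATAF]. Semicontinuity of reflection coefficients under a single limit is due to Remling [R2], and related entropies appear in [BD, KS]. The point of (1.2) is that it holds for every $W$, on an arbitrary set of energies, uniformly in $k$.

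Here is the resulting quantitative form of Remling's theorem.

**Theorem 1.5.** *Let $A\subset[-C,C]$, and let $\mathcal K\subset\mathcal J^C$ be closed and disjoint from $\mathcal R(A)$. There are $M,\eta>0$, depending only on $A,C,\mathcal K$, with the following properties.*

*(a) If $J$ is a half line matrix, $\|J\|\le C$, $0<\delta\le1$, and $|\{t\in A:w(t)<\delta\}|\le\eta$, then*
$$\#\{n\ge1:S^nJ\in\mathcal K\}\le M\log(2/\delta).$$

*(b) If $W\in\mathcal J^C$ has positive $a(n)$, then for all $N$,*
$$\#\{1\le n\le N:S^nW\in\mathcal K\}\le M\Big(1+\int_A\log\|T_N(t)\|\,dt\Big).$$

To recover [R1, Theorem 1.4], take $A=\Sigma_{ac}$ and let $\mathcal K$ be a small closed neighborhood of any $W\notin\mathcal R(A)$. The hypothesis of (a) holds for small $\delta$, so $W$ is not a right limit.

Both logarithms are optimal (Sect. 7). The constants $\ell,\eta,M$ come from compactness and are not explicit.

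### 1.5. Further consequences of Theorem 1.4

Taking expectations in Theorem 1.5(b) and dividing by $N$ gives a linear estimate in Kotani's theorem, which is the case $\gamma=0$ on $A$.

**Corollary 1.6.** *Let $A,\mathcal K,M$ be as in Theorem 1.5. For every shift invariant probability measure $\mathbb P$ on $\mathcal J^C$ with $\log a(0)$ integrable,*
$$\mathbb P(\mathcal K)\le M\int_A\gamma(t)\,dt,\qquad\gamma(t)=\lim_{N\to\infty}N^{-1}\mathbb E\log\|T_N(t)\|.$$

The exact constant in (1.2) restricts right limits outside $\Sigma_{ac}$ as well.

**Corollary 1.7.** *Let $U\in\mathcal J^C$ have positive $a(n)$, and suppose that $S^{n_j}U\to W$ and $n_{j+1}-n_j\to\infty$. Then the transfer matrices of $U$ satisfy*
$$\limsup_{k\to\infty}\frac2k\log\|T_{n_k}(t)\|\ge\lambda_W(t)\quad\text{for almost every }t\in\mathbb R.$$

### 1.6. Organization of this paper

Sect. 2 contains three lemmas on Herglotz functions. Theorems 1.4 and 1.5 and Corollary 1.7 are proved in Sect. 3. The oracle is constructed in Sect. 4, and the lower bounds are obtained in Sect. 5. Sect. 6 studies the numbers $E_n$ and completes the proofs of Theorems 1.1–1.3. Sect. 7 shows what cannot be improved.

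## 2. Logarithms of Herglotz functions

Let $\mathcal H$ be the set of holomorphic maps $\mathbb C^+\to\mathbb C^+$, with locally uniform convergence. For compact $Y\subset\mathbb C^+$, the set $\mathcal H_Y=\{F\in\mathcal H:F(i)\in Y\}$ is compact.

**Lemma 2.1.** *The map $F\mapsto\log|F|$ from $\mathcal H_Y$ to $L^2(A)$ is bounded and weakly continuous.*

*Proof.* Transplant $\log F$ to the unit disk, with $i$ going to $0$. Its imaginary part lies in $(0,\pi)$ and its value at $0$ is bounded, so these functions form a bounded subset of $H^2$. On such a set, pointwise convergence implies weak convergence. Since $A$ is bounded, the change of variable has derivative bounded above and below on $A$. ∎

Suppose that all $a(n)>0$. Both $m_-$ and $-m_+$ solve the Riccati equation
$$y(n)=z-b(n)-\frac{a(n-1)^2}{y(n-1)}.\tag{2.1}$$
For real $z$, each step is an automorphism of $\mathbb C^+$, and $-\overline{m_+}$ is also a solution. In terms of the hyperbolic distance $\rho$,
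$$\lambda(x,y)=2\log\cosh\tfrac12\rho(x,-\bar y).\tag{2.2}$$
Hence, for almost every real $t$,
$$\lambda(y(n),m_+(n,t))\ \text{ is independent of }n\tag{2.3}$$
for every solution $y$ of (2.1) with values in $\mathbb C^+$. In particular, $\lambda_{SW}=\lambda_W$.

If some $a(n)=0$, then one of $m_\pm$ is a real rational function, and $\lambda_W=\infty$ almost everywhere.

For nonreal $z$, the equation forgets its initial value. This is the contraction property used in [BP] and [R1, Appendix].

**Lemma 2.2.** *Let $W\in\mathcal J^C$ have positive $a(n)$, and let $h\in\mathbb C^+$ and $n'\ge n+2$. Let $g(z)$ be the value at $n'$ of the solution of (2.1) with $y(n)=h$. Then $g\in\mathcal H_Y$, with $Y$ depending only on $C$. As $n'-n\to\infty$, we have $g-m_-(n',\cdot)\to0$ locally uniformly, and uniformly in $W$ and $h$.*

*Proof.* Put $v=\operatorname{Im}z$. From the first step on, $\operatorname{Im}y\ge v$, and from the second step on, $|y|\le|z|+C+C^2/v$. For two such solutions, consider $|y-y'|(\operatorname{Im}y\operatorname{Im}y')^{-1/2}$. The map $y\mapsto-a^2/y$ preserves this quantity and produces imaginary parts at most $C^2/v$. Adding $z-b$ then multiplies the quantity by at most $(1+v^2/C^2)^{-1}$. ∎

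We next write $\mathcal L_A$ as a supremum of continuous functions, in the spirit of the variational principle for entropy in [KS]. A *test pair* $h=(h^-,h^+)$ consists of two Borel functions $A\to\mathbb C^+$ with finitely many values. Put
$$\Lambda_h(W)=\log\frac{|m_++m_-|^2}4+\log\frac{4\operatorname{Im}h^-}{|m_++h^-|^2}+\log\frac{4\operatorname{Im}h^+}{|m_-+h^+|^2}.$$
This is a function of $t\in A$. Where $\lambda_W$ is finite,
$$\Lambda_h(W)=\lambda_W-\lambda(h^-,m_+)-\lambda(m_-,h^+).\tag{2.4}$$

**Lemma 2.3.** *For each test pair, $\Lambda_h:\mathcal J^C\to L^2(A)$ is bounded and weakly continuous. Moreover,*
$$\mathcal L_A(W)=\sup_h\int_A\Lambda_h(W)\,dt.$$
*In particular, $\mathcal L_A$ is lower semicontinuous and $\mathcal R(A)\cap\mathcal J^C$ is closed.*

*Proof.* The first claim follows from Lemma 2.1, applied to $m_++m_-$ and to $m_\pm+c$ for the finitely many values $c$ of $h^\mp$.

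For the second, choose a dense sequence $c_1,c_2,\ldots$ in $\mathbb C^+$. If $\operatorname{Im}m\ge0$, then
$$\sup_j\frac{4\operatorname{Im}c_j}{|m+c_j|^2}=\sup_{c\in\mathbb C^+}\frac{4\operatorname{Im}c}{|m+c|^2}=\frac1{\operatorname{Im}m}\in(0,\infty].$$
So $\Lambda_h(W)\le\lambda_W$ for every $h$. Let $h_r^\mp(t)$ be the first maximizer among $c_1,\ldots,c_r$ for $m=m_\pm(t)$. Then the integrable functions $\Lambda_{h_r}(W)$ increase to $\lambda_W$, and monotone convergence applies. ∎

## 3. Proof of Theorems 1.4 and 1.5

*Proof of Theorem 1.4.* By Lemma 2.3 and compactness, there are a finite set $\mathcal G$ of test pairs and an $\epsilon>0$ such that
$$\max_{h\in\mathcal G}\int_A\Lambda_h(W)\,dt\ge f(W)+3\epsilon\qquad(W\in\mathcal J^C).\tag{3.1}$$
We will take $\eta<|A|$. Then (1.2) is trivial if some $a(n)=0$, so we exclude this case.

Given $W$ and $n_1<\cdots<n_k$, let $h_j\in\mathcal G$ attain the maximum for $S^{n_j}W$, and put $\Lambda_j=\Lambda_{h_j}(S^{n_j}W)$. For $j<k$, solve (2.1) with $z=t$ and $y(n_j)=h_j^-(t)$, and let $g_j(t)=y(n_{j+1})$. Writing $m_\pm^j=m_\pm(n_j,t)$, define
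$$X_j=\frac{(g_j+m_+^{j+1})(m_-^{j+1}+h_{j+1}^+)}{(m_-^{j+1}+m_+^{j+1})(g_j+h_{j+1}^+)}.$$
I claim that almost everywhere on $A$,
$$\sum_{j=1}^k\Lambda_j+2\sum_{j=1}^{k-1}\log|X_j|\le\lambda_W.\tag{3.2}$$

We may assume that $\lambda_W(t)<\infty$. By (2.3), $\lambda(h_j^-,m_+^j)=\lambda(g_j,m_+^{j+1})$. The definition of $\lambda$ gives
$$\lambda(g_j,m_+^{j+1})+\lambda(m_-^{j+1},h_{j+1}^+)=\lambda(m_-^{j+1},m_+^{j+1})+\lambda(g_j,h_{j+1}^+)+2\log|X_j|,$$
because the same four imaginary parts occur on both sides. The first term on the right is $\lambda_W$, and the second is nonnegative. Thus
$$\lambda(h_j^-,m_+^j)+\lambda(m_-^{j+1},h_{j+1}^+)\ge\lambda_W+2\log|X_j|.$$
Now sum (2.4) over $j$, use this inequality $k-1$ times, and drop the two remaining terms $-\lambda(m_-^1,h_1^+)$ and $-\lambda(h_k^-,m_+^k)$. This proves (3.2).

It remains to see that $\log|X_j|$ is small on average. Partition $A$ into finitely many Borel sets on which all test pairs from $\mathcal G$ are constant. On each piece, the four factors of $X_j$ are boundary values of functions from a fixed set $\mathcal H_Y$, provided $n_{j+1}-n_j\ge2$. Each factor of the numerator differs from the one below it by $\pm(g_j-m_-^{j+1})$. By Lemma 2.2, this difference tends to zero in $\mathbb C^+$ as $n_{j+1}-n_j\to\infty$.

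By Lemma 2.1, the integral of $\log|F|$ over a piece is uniformly continuous on the compact set $\mathcal H_Y$. So there is an $\ell\ge2$, depending only on $A,C,\mathcal G,\epsilon$, such that
$$\Big|2\int_A\log|X_j|\,dt\Big|\le\epsilon\quad\text{if }n_{j+1}-n_j\ge\ell.$$
The functions $\Lambda_j$ and $2\log|X_j|$ are also uniformly bounded in $L^2(A)$. Hence we can fix $\eta>0$ so that their integrals over sets of measure at most $\eta$ have modulus at most $\epsilon$. Integrating (3.2) over $A'$ and using (3.1), we obtain
$$\mathcal L_{A'}(W)\ge\sum_{j=1}^k\big(f(S^{n_j}W)+2\epsilon\big)-2(k-1)\epsilon.\qquad∎$$

*Proof of Theorem 1.5.* Choose a closed neighborhood $\mathcal K'$ of $\mathcal K$ in $\mathcal J^{3C}$ that is disjoint from $\mathcal R(A)$. By Lemma 2.3 and compactness, the maximum of finitely many functions $\int_A\Lambda_h$ is at least some $2c>0$ on $\mathcal K'$. Let $f$ be this maximum minus $c$. Theorem 1.4, applied to each residue class modulo $\ell$, gives
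$$\#\{n\in\mathbb Z:S^nU\in\mathcal K'\}\le\frac\ell c\,\mathcal L_{A'}(U)\qquad(U\in\mathcal J^{3C},\ |A\setminus A'|\le\eta).\tag{3.3}$$
There is also an $r$ such that any element of $\mathcal J^{3C}$ that agrees on $[-r,r]$ with an element of $\mathcal K$ lies in $\mathcal K'$.

Let $y_0(t)=\frac12(t+i\sqrt{4C^2-t^2})$. This is the fixed point of (2.1) for $a=C$, $b=0$, and it stays in a compact subset of $\mathbb C^+$ for $|t|\le C$.

(a) Extend $J$ to $U\in\mathcal J^{3C}$ by $a(n)=C$, $b(n)=0$ for $n\le0$. Then $m_-=y_0$ and $\operatorname{Im}m_+=\pi C^2w$. Take $A'=A\cap\{w\ge\delta\}$. Lemma 2.1 bounds the integral of $\log|m_++m_-|$, so
$$\mathcal L_{A'}(U)\le c_0+|A|\log(1/\delta),$$
with $c_0$ independent of $J$. If $n>r$ and $S^nJ\in\mathcal K$, then $S^nU\in\mathcal K'$. Now use (3.3).

(b) Define $W^N\in\mathcal J^{3C}$ by keeping $(a(n-1),b(n))$ for $1\le n\le N$ and replacing all other such pairs by $(C,0)$. For this matrix, $m_-(0,t)=-\overline{m_+(N,t)}=y_0$. The transfer matrix acts as the linear fractional map taking $y(0)$ to $y(N)$, and $\rho(T_Ni,i)=2\log\|T_N\|$. So (2.2) gives
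$$\lambda_{W^N}(t)\le\rho(T_Ny_0,y_0)\le2\log\|T_N(t)\|+c_1\qquad(|t|\le C),\tag{3.4}$$
where $c_1$ depends only on $C$. If $r<n<N-r$ and $S^nW\in\mathcal K$, then $S^nW^N\in\mathcal K'$. Again (3.3) applies. ∎

*Proof of Corollary 1.7.* If the claim fails, there are numbers $c<c'$ and $k_0$, and a bounded set $A$ of positive measure, such that on $A$ we have $\lambda_W>c'$ and $2\log\|T_{n_k}\|\le ck$ for all $k\ge k_0$. Increase $C$ so that $A\subset[-C,C]$.

Lemma 2.3 provides a continuous $f<\mathcal L_A$ on $\mathcal J^{3C}$ with $f(W)>c'|A|$. For large $j_0$, the sites $n_j$ with $j_0\le j<k$ are $\ell$-separated and satisfy $f(S^{n_j}U^{n_k})>c'|A|$, where $U^{n_k}$ is the truncation defined above. Then (1.2) and (3.4) give $(k-j_0)c'\le ck+c_1$, which is false for large $k$. ∎

## 4. Construction of the oracle

The idea is to find coordinates in which prediction is linear. Let $A\subset[-2,2]$ and $W\in\mathcal R(A)\cap\mathcal J^2$. Write $z=\zeta+\zeta^{-1}$, and let $\widetilde A,\widetilde B$ be the preimages of $A,B$ on the unit circle $\mathbb T$. As in the Marchenko representation [HMR], we combine past and future into one function:
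$$
F(\zeta)=\begin{cases}
z-b(0)-m_-(z)=a(-1)^2\langle\delta_{-1},(z-W_{<0})^{-1}\delta_{-1}\rangle,&|\zeta|<1,\\[2pt]
z-b(0)+m_+(z)=\langle\delta_0,(z-W_{\ge0})^{-1}\delta_0\rangle^{-1},&|\zeta|>1.
\end{cases}
$$
The two sides of $\mathbb T$ correspond to opposite sides of $[-2,2]$. So the reflectionless condition says that the inner and outer boundary values of $F$ agree almost everywhere on $\widetilde A$.

For nonreal $\zeta$, the numbers $F(\zeta)$ and $\zeta$ lie in the same open half plane. For real $\zeta\ne0,\pm1$, they have the same sign, because $\|W\|\le2$. The quotient $F/\zeta$ equals $a(-1)^2>0$ at $0$, and $1$ at $\infty$. Thus $F/\zeta$ omits $(-\infty,0]$, and
$$u=\frac{\sqrt{F/\zeta}-1}{\sqrt{F/\zeta}+1}$$
is holomorphic off $\mathbb T$, with $|u|<1$.

Near infinity, $F=\zeta-b(0)+(1-a(0)^2)\zeta^{-1}+O(\zeta^{-2})$, so
$$u=-\frac{b(0)}{4\zeta}-\frac{a(0)^2-1+b(0)^2/2}{4\zeta^2}+O(\zeta^{-3}).$$
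Near zero, $F/\zeta=a(-1)^2(1+\sum_{k\ge1}\pi_k\zeta^k)$, where $\pi_k$ is a polynomial in the first $k$ of the numbers $b(-1),a(-2)^2,b(-2),\ldots$. Write $u=\sum_{k\ge0}u_k\zeta^k$ in the disk. Then $u_k$ depends only on the $k+1$ terms that precede $b(0)$ in the two-sided version of (1.1). It is a polynomial in the corresponding $a(n),b(n)$ and in $(1+a(-1))^{-1}$, so it extends continuously to $\mathcal J^2$.

Let $P$ be a real monic polynomial of degree $L-1$ with $\int_B|P|=E_{L-1}$, and put
$$Q(\zeta)=(1-\zeta^2)\zeta^{L-1}P(\zeta+\zeta^{-1})=\sum_{j=0}^{2L}q_j\zeta^j,\qquad q_0=1.$$

**Proposition 4.1.** *For every $W\in\mathcal R(A)\cap\mathcal J^2$, the guesses*
$$b(0)\approx-4\sum_{j=1}^{2L}q_ju_{j-1},\qquad
a(0)^2\approx1-\frac{b(0)^2}2-q_1b(0)-4\sum_{j=2}^{2L}q_ju_{j-2}$$
*are off by at most $\frac8\pi E_{L-1}$. Each uses only the $2L$ preceding terms.*

*Proof.* Let $\varphi$ be the inner minus the outer boundary value of $u$. Then $|\varphi|\le2$, and $\varphi=0$ almost everywhere on $\widetilde A$. Its Fourier coefficients satisfy
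$$\widehat\varphi(k)=u_k\quad(k\ge0),\qquad4\widehat\varphi(-1)=b(0),\qquad4\widehat\varphi(-2)=a(0)^2-1+\tfrac12b(0)^2.$$
Since $|Q(e^{i\theta})|=|2\sin\theta\,P(2\cos\theta)|$, we have for every $k$
$$\Big|\sum_{j=0}^{2L}q_j\widehat\varphi(k+j)\Big|\le2\int_{\widetilde B}|Q|\,\frac{d\theta}{2\pi}=\frac2\pi E_{L-1}.$$
Take $k=-1$ and $k=-2$. ∎

If $\sigma_{ess}(J)\subset[-2,2]$ and $\Sigma_{ac}\supset A$, then every right limit of $J$ has norm at most $2$ [LS2], and it lies in $\mathcal R(A)$ by Theorem 1.5. The guesses are continuous in the coefficients, so the upper bound of Theorem 1.2(a) follows.

Theorem 1.2(d) is Theorem 1.5(a) for the closed set of those $W\in\mathcal J^2$ for which one of the two guesses is off by at least $\frac8\pi E_{L-1}+\epsilon$.

## 5. Lower bounds for the error

We need half line matrices in which a given pattern recurs. The following lemma adapts a construction from [R1, Sect. 7]. We call the coefficients $a=1$, $b=0$ *free*.

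**Lemma 5.1.** *Let $A\subset[-2,2]$. Let $W_k$ be uniformly bounded whole line matrices with positive $a(n)$, each free outside a finite set, such that $\lambda_{W_k}\to0$ in measure on $A$. After passing to a subsequence, place their non-free parts one after another on the half line, separated by free stretches whose lengths tend to infinity. The resulting matrix $J$ has $\Sigma_{ac}\supset A$. If $\|W_k\|\to2$, then $\sigma_{ess}(J)\subset[-2,2]$.*

*Proof.* For $|t|<2$, let $y_0(t)\in\mathbb C^+$ be the fixed point of the free equation (2.1). Let $\Phi_k$ be the automorphism that propagates solutions across the non-free part of $W_k$. By (2.2), $\rho(\Phi_ky_0,y_0)\to0$ in measure on $A$. Choose the subsequence so that these distances are summable almost everywhere on $A$.

Let $U_k$ be the whole line matrix that contains the first $k$ parts and is free elsewhere. By the triangle inequality, $\sup_k\lambda_{U_k}<\infty$ almost everywhere on $A$. The $U_k$ converge to the free extension $U$ of $J$. Apply the semicontinuity from Lemma 2.3 on the sets $\{t\in A:\sup_k\lambda_{U_k}\le r\}$. This shows that $\lambda_U<\infty$, and hence $w>0$, almost everywhere on $A$.

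Every right limit of $J$ is a limit of shifts of the $W_k$ with $k\to\infty$, so its norm is at most $\limsup\|W_k\|$. The essential spectrum is the closure of the union of the spectra of the right limits [LS2], which gives the last claim. ∎

*Proof of the lower bound in Theorem 1.2(a).* Put
$$E'=\min_{P=t^L+\cdots}\int_B|P(t)|\sqrt{4-t^2}\,dt.$$
Since $\sqrt{4-t^2}\ge\frac12(4-t^2)$, we have $E'\ge\frac12E_{L+2}$. By duality, there is a real $\phi$ with $|\phi|\le\chi_B$ such that
$$\int t^j\phi(t)\sqrt{4-t^2}\,dt=\begin{cases}0,&0\le j<L,\\E',&j=L.\end{cases}$$
Following [R1, Sect. 5], we divide the free spectral measure unevenly between the half lines. Define $W$ by
$$m_+=\int\frac{d\nu_+(t)}{t-z},\qquad m_-=z+\int\frac{d\nu_-(t)}{t-z},\qquad d\nu_\pm=(1\pm\phi)\frac{\sqrt{4-t^2}}{2\pi}\,dt.$$
Then $m_++m_-=\sqrt{z^2-4}$, which is purely imaginary on $(-2,2)$. On $A$, the functions $m_\pm$ have equal imaginary parts. So $W\in\mathcal R(A)$.

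The moments of $\nu_\pm$ of order less than $L$ are the free ones, and the $L$th moment of $\nu_+$ exceeds the free one by $E'/2\pi$. Compare this with the continued fraction
$$-m_+=\cfrac{a(0)^2}{z-b(1)-\cfrac{a(1)^2}{z-\cdots}}$$
and its analog for $m_-$. We find that $b(0)$ and the $L$ terms on either side of it are free, while the next term on the right exceeds its free value by $E'/2\pi$.

To apply Lemma 5.1, approximate $1\pm\phi$ in $L^2(-2,2)$ by reciprocals of polynomials that are positive on $[-2,2]$. The resulting measures are of Bernstein–Szegő type [Sz, Sect. 2.6], so they define matrices $W_k$ that are free outside finite sets. Their coefficients converge to those of $W$. Their $m$ functions converge in $L^2(-2,2)$ and locally uniformly off $[-2,2]$. An eigenvalue of $W_k$ outside $[-2,2]$ is a zero of the sum of its $m$ functions, so $\|W_k\|\to2$.

Now reset the coefficients of $W_k$ with $|n|\le L+1$ to those of $W$. This change tends to zero in norm, and by (2.1) it preserves the convergence of the $m$ functions in measure on $A$. Thus $\lambda_{W_k}\to\lambda_W=0$ in measure on $A$.

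Lemma 5.1 gives an admissible $J$ in which, infinitely often, $2L+1$ free terms are followed by a deviation of $E'/2\pi$. Replacing $\phi$ by $-\phi$ gives a second matrix with deviation $-E'/2\pi$, at positions of the same parity. Every oracle has error at least $E'/2\pi\ge E_{L+2}/4\pi$ on one of the two. ∎

*Proof of the lower bound in Theorem 1.3.* Write $A=2\cos I$, with $I\subset(0,\pi/2)$ compact. Let $\mathcal A$ be the Banach algebra of restrictions to $I$ of absolutely convergent Fourier series. It contains $1/\sin\theta$, and the exponentials $e^{in\theta}$ have norm at most one. For small real $V\in\ell^1(\mathbb Z)$, solve the equation for the Jost solution,
$$\psi(n)=e^{in\theta}-\sum_{m<n}\frac{\sin(n-m)\theta}{\sin\theta}V(m)\psi(m),$$
by its Neumann series in $\ell^\infty(\mathbb Z;\mathcal A)$, and put $r_V=\sum_me^{im\theta}V(m)\psi(m)$.

The map $V\mapsto r_V\in\mathcal A$ is analytic near $0$. Its derivative at $0$ is $V\mapsto\widehat V(2\theta)$, where $\widehat V(x)=\sum V(m)e^{imx}$. If $V$ has finite support, the coefficient of $e^{-in\theta}$ in $\psi(n)$ for large $n$ is $r_V/(2i\sin\theta)$, so
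$$\lambda_V(2\cos\theta)=\log\Big(1+\frac{|r_V(\theta)|^2}{4\sin^2\theta}\Big).\tag{5.1}$$

I claim that the real linear map
$$\Gamma:\ell^1\to\mathcal A\times\mathbb R^{L+1},\qquad\Gamma V=\big(\widehat V(2\theta)|_I,\ V|_{[-L,0]}\big),$$
is onto, and that each $y$ has a preimage of norm at most $e^{cL}\|y\|$.

Indeed, for $g\in\mathcal A$, the function $g(x/2)$ on $2I$ extends to an absolutely convergent Fourier series of norm at most a constant times $\|g\|$, since $e^{ix/2}$ has such an extension. Multiply by a smooth cutoff that equals one on $2I$ and is supported in $(0,\pi)$, and add the reflected complex conjugate. This gives a real $V$ with first component $g$.

To correct the second component, fix a smooth even $\chi\ge0$ that is positive near $0$ and vanishes on $2I$. Add $\chi(x)\sum_{m=-L}^0c_me^{imx}$ to $\widehat V$, with real $c_m$. The resulting change of $V|_{[-L,0]}$ is given by the Toeplitz matrix of $\chi$. Its least eigenvalue is at least $e^{-c'L}$, by the Remez inequality for trigonometric polynomials on an arc. This proves the claim.

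On the ball of radius $s$, the map $V\mapsto(r_V,V|_{[-L,0]})$ differs from $\Gamma$ by a map with Lipschitz constant $O(s)$. Take $s\le C$ to be a small multiple of $e^{-cL}$. By successive approximation (Graves' theorem [G]), the image of this ball contains the ball of radius $se^{-cL}/2$.

We thus obtain potentials $V_\pm$ with $r_{V_\pm}=0$ on $I$, $V_\pm=0$ on $[-L,-1]$, and $V_\pm(0)=\pm e^{-c_1L}$. By (5.1), Lemma 5.1 applies to their truncations. As before, every oracle has error at least $e^{-c_1L}$ on one of the two resulting half line potentials. ∎

## 6. The numbers $E_n$

*Proof of Theorem 1.2(b), (c).* We may assume that $|B|>0$. Let $\tau_m$ be the monic Chebyshev polynomial, $\tau_m(2\cos\theta)=2\cos m\theta$. Multiplying a minimizer by $\tau_m$ shows that
$$E_{n+m}\le2E_n.\tag{6.1}$$

For the other claims we use a classical device from the Markov moment problem and the theory of analytic capacity [KN, P]. Let $\mathcal F$ consist of the holomorphic functions $f$ on the complement of $[-2,2]$ in the sphere that satisfy $|f|<1$, $f(\infty)=0$ and $f(\bar z)=\overline{f(z)}$, and have real boundary values almost everywhere on $A$. The function $4\operatorname{artanh}$ maps the unit disk onto the strip $|\operatorname{Im}z|<\pi$. So, by the Poisson formula, the members of $\mathcal F$ are exactly the functions
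$$f(z)=\tanh\Big(\frac14\int\frac{\phi(t)\,dt}{z-t}\Big),\qquad\phi\text{ real},\quad|\phi|\le\chi_B.$$
We have $f=O(z^{-n})$ precisely when the moments of $\phi$ of order less than $n-1$ vanish. By duality, the largest coefficient of $z^{-n}$ among such $f$ is
$$s_n=\tfrac14E_{n-1}.$$

The class $\mathcal F$ is closed under multiplication, so $s_{m+n}\ge s_ms_n$. Since $s_1=|B|/4$, this gives $E_{n+1}\ge\frac14|B|E_n$. It also shows that $s_n^{1/n}$ converges to its supremum, which we call $\sigma(B)$.

To see that $s_n\to0$, let $f_n$ be extremal. By the Schwarz lemma, $f_n(\zeta+\zeta^{-1})=\zeta^ng_n(\zeta)$ in the unit disk, with $|g_n|\le1$ and $g_n(0)=s_n$. On $\widetilde A$, we have $\overline{g_n}=\zeta^{2n}g_n$, and the right side tends to zero weakly in $L^2(\mathbb T)$. So every weak limit point of $g_n$ is an $H^\infty$ function that vanishes on $\widetilde A$, and hence identically. This proves (b).

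In view of (a), part (c) follows once we show that $\sigma(B)=\kappa$. (The number $\kappa$ is Ullman's minimal carrier capacity of $\chi_B\,dt$; see [ST], also for the standard properties of capacity used below.)

Let $B'\subset B$ have full measure, and let $K\subset B'$ be compact, with $|K|>0$. The Chebyshev polynomials of $K$ show that $\sigma(K)\le\operatorname{cap}K$. Since $\sigma$ is a supremum, the numbers $E_n$ belonging to $K$ are at most $4(\operatorname{cap}B')^{n+1}$. Minimizers have their zeros in $[-2,2]$ and so are bounded by $4^n$ there. Hence these numbers tend to those of $B$ as $|B\setminus K|\to0$. Thus $\sigma(B)\le\kappa$.

Conversely, let $r>\sigma(B)$, and let $P_n$ be minimizers for $B$. Then $\sum r^{-n}\int_B|P_n|<\infty$, so almost every point of $B$ lies in
$$\bigcup_m\{t\in[-2,2]:|P_n(t)|\le r^n\text{ for all }n\ge m\}.$$
This is an increasing union of compact sets of capacity at most $r$. Therefore $\kappa\le r$. ∎

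The upper bound in Theorem 1.3 now follows by dividing the operators by $1+C/2$. The rescaled set $B$ omits an interval, so $\kappa<1$.

*Proof of Theorem 1.1.* Choose $C$ so that $A\subset[-C,C]$ and all the operators in question lie in $\mathcal J^C$. Rescale and apply Proposition 4.1 with $L$ large. Since $E_{L-1}\to0$, any $L$ consecutive values of a $\mathcal V$-valued potential in $\mathcal R(A)$ determine the next one.

A two-sided orbit of a map on a finite set is periodic. So all these potentials have the common period $p=((\#\mathcal V)^L)!$. Now apply Theorem 1.5(b) to the closed set of $\mathcal V$-valued potentials with $V(p)\ne V(0)$. ∎

## 7. Three examples

*The logarithms in Theorem 1.5 are optimal.* Let $A\subset(-2,2)$ be a compact interval, and let $W$ be the Schrödinger operator with $V(0)=1$ and $V=0$ elsewhere. Then $\lambda_W=\log(1+(4-t^2)^{-1})>0$ on $A$, so $W$ has a closed neighborhood $\mathcal K\subset\mathcal J^3$ disjoint from $\mathcal R(A)$.

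A half line potential consisting of $k$ such bumps, placed far apart and far from the origin, visits $\mathcal K$ at least $k$ times. Free steps of (2.1) are rotations about the free fixed point, and each bump changes the distance to that point by a bounded amount. Hence, on $A$,
$$w\ge e^{-c(k+1)},\qquad\log\|T_N\|\le c(k+1).$$
Both bounds of Theorem 1.5 are thus attained up to a constant factor.

*Theorem 1.4 has no pointwise version.* Place the same bump at every multiple of $\ell$. The discriminant of this periodic operator is $2\cos\ell\theta-\sin\ell\theta/\sin\theta$. So its spectrum meets $A$ in a set $A_\ell$ whose measure stays bounded below as $\ell\to\infty$. On $A_\ell$ we have $\lambda=0$, although there are infinitely many widely separated bumps. Integration over $t$, and some restriction on $|A\setminus A'|$, are therefore needed in (1.2).

*The oracle can be arbitrarily slow.* Given small summable numbers $\beta_k>0$ and any integers $N_k\to\infty$, let
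$$B=\bigcup_k\{t\in[-2,2]:|\tau_{N_k}(t)|<2\beta_k\}.$$
Then $A=[-2,2]\setminus B$ is compact, and $|B|\le2\pi\sum\beta_k$. The solution of $f+1/f=\tau_{N_k}/\beta_k$ with $|f|<1$ belongs to $\mathcal F$ and behaves like $\beta_kz^{-N_k}$ at infinity. Thus $E_{N_k-1}\ge4\beta_k$. By (6.1) and Theorem 1.2(a),
$$e_L(A)\ge\frac{\beta_k}{2\pi}\qquad\text{whenever }L+2<N_k.$$
The $N_k$ may grow as fast as we like. So no rate in the Oracle Theorem can depend on $|A|$ alone, even when $|A|$ is close to $4$.

## References

[A] K. R. Acharya, Remling's theorem for vector-valued discrete Schrödinger operators, arXiv:2603.00299.

[ATAF] P. W. Anderson, D. J. Thouless, E. Abrahams, and D. S. Fisher, New method for a scaling theory of localization, *Phys. Rev. B* 22 (1980).

[BD] R. Bessonov and S. Denisov, A spectral Szegő theorem on the real line, *Adv. Math.* 359 (2020).

[BLY] R. Bessonov, M. Lukić, and P. Yuditskii, Reflectionless canonical systems, I. Arov gauge and right limits, arXiv:2011.05261.

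[BP] S. V. Breimesser and D. B. Pearson, Asymptotic value distribution for solutions of the Schrödinger equation, *Math. Phys. Anal. Geom.* 3 (2000).

[BRZ] J. Breuer, E. Ryckman, and M. Zinchenko, Right limits and reflectionless measures for CMV matrices, *Comm. Math. Phys.* 292 (2009).

[CF] S. L. Carvalho and D. C. P. Freitas, The Oracle Theorem for matrix-valued Jacobi operators, arXiv:2607.03507.

[G] L. M. Graves, Some mapping theorems, *Duke Math. J.* 17 (1950).

[KS] R. Killip and B. Simon, Sum rules for Jacobi matrices and their applications to spectral theory, *Ann. of Math.* 158 (2003).

[Ko] S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators, in *Stochastic Analysis*, North-Holland, 1984.

[KN] M. G. Krein and A. A. Nudelman, *The Markov Moment Problem and Extremal Problems*, AMS, 1977.

[Kr] H. Krüger, Probabilistic averages of Jacobi operators, *Comm. Math. Phys.* 295 (2010).

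[LS1] Y. Last and B. Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators, *Invent. Math.* 135 (1999).

[LS2] Y. Last and B. Simon, The essential spectrum of Schrödinger, Jacobi, and CMV operators, *J. Anal. Math.* 98 (2006).

[P] Ch. Pommerenke, Über die analytische Kapazität, *Arch. Math.* 11 (1960).

[R1] C. Remling, The absolutely continuous spectrum of Jacobi matrices, *Ann. of Math.* 174 (2011), 125–171.

[R2] C. Remling, Generalized reflection coefficients, *Comm. Math. Phys.* 337 (2015).

[ST] H. Stahl and V. Totik, *General Orthogonal Polynomials*, Cambridge University Press, 1992.

[Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., AMS, 1975.
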